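\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\spr}{\mathsf{sp}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\sub}[1]{\smallskip\noindent\emph{#1}}

\title{Transport between Bases and Rank-Free Cheeger Rounding\\ for Submodular Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a graph of conductance $\phi$, spectral partitioning finds a cut of conductance $O(\sqrt\phi)$. In a submodular hypergraph, every hyperedge has its own submodular cut function, and the known polynomial-time guarantees are worse by a factor that grows with the rank $r$ or the number $n$ of vertices. Li and Milenkovic conjectured that improving the dependence on $r$ is NP-hard.

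We show how to compute, between any two bases of a submodular function on $r$ elements, a transport plan whose mass across each set is at most $O(\sqrt{r\log r})$ times the slack of the two bases on that set. This has two applications.

1. A randomized polynomial-time algorithm that finds a cut of conductance $O(\sqrt\phi)$ in every submodular hypergraph, with an absolute constant.

2. An $O(\sqrt{r\log r\log n})$-approximation for sparsest cut with arbitrary vertex weights.

Both algorithms use only value queries, and the cut functions need not be symmetric. The first guarantee is optimal under the Small-Set Expansion Hypothesis, and it also removes the logarithmic factors from the known bounds for ordinary hypergraphs and directed graphs. In the second, the exponent of $r$ is optimal for polynomially many queries.
\end{abstract}

\section{Introduction}\label{sec:intro}

Cheeger's inequality for graphs~\cite{AM85,Alo86} comes with an algorithm. If a graph has conductance $\phi$, then some level set of the second eigenvector of its Laplacian has conductance $O(\sqrt\phi)$. The guarantee does not depend on the size of the graph. Under the Small-Set Expansion Hypothesis (SSEH), it cannot be improved to $o(\sqrt\phi)$ in polynomial time~\cite{RST12}.

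The inequality has been carried over to hypergraphs~\cite{Lou15,CLTZ18}, to directed graphs~\cite{Yos16}, and to submodular hypergraphs~\cite{Yos19,LM18}, which contain both. The Laplacians of these models are non-linear, and their second eigenvalue can be SSEH-hard to compute. As a result, the algorithmic guarantees have remained weaker than the one for graphs. In this paper, we recover the guarantee for graphs in the most general of these models.

\head{Submodular Hypergraphs.}
A submodular hypergraph $H$ has a set $V$ of $n\ge2$ vertices and a collection $E$ of hyperedges $e\subseteq V$. Each hyperedge has a weight $w_e>0$ and a submodular \emph{cut function} $F_e:2^e\to\R_{\ge0}$ with $F_e(\emptyset)=F_e(e)=0$, which we access by value queries. We do not assume that $F_e(S)=F_e(e\setminus S)$. The \emph{rank} is $r:=\max_e|e|\ge 2$, and the cost of $S\subseteq V$ is
$$F(S):=\sum_{e\in E}w_eF_e(S\cap e).$$
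We call $H$ \emph{normalized} if every $F_e$ takes values in $[0,1]$. This is the model of Yoshida~\cite{Yos19} and, for symmetric cut functions, of Li and Milenkovic~\cite{LM18}. Directed and undirected graphs and hypergraphs are special cases.

\head{Conductance.}
The degree of a vertex $u$ is $\omega_u:=\sum_{e\ni u}w_e$, which we assume to be positive. We write $\omega(S):=\sum_{u\in S}\omega_u$, and define
$$\phi(S):=\frac{F(S)}{\min\{\omega(S),\omega(V\setminus S)\}},\qquad \phi_H:=\min_{\emptyset\ne S\subsetneq V}\phi(S).$$

\head{The Open Problem.}
For normalized $H$ with symmetric cut functions, Li and Milenkovic~\cite{LM18} find a set of conductance $O(\sqrt{r\phi_H})$. They conjectured that improving the dependence on the rank is NP-hard; we follow the formulation of the conjecture in~\cite[Section~1]{COT23}. Yoshida~\cite{Yos19} also handles asymmetric functions. His guarantee loses a factor polylogarithmic in $n$ and $|E|$, and has an additive error governed by a parameter $\epsilon$, for which the running time is $(n|E|)^{\mathrm{poly}(1/\epsilon)}$. Even in the classical special cases, the best bounds we know of are $O(\sqrt{\phi_H\log r})$ for hypergraphs~\cite{CLTZ18} and $O(\sqrt{\phi_H\log(1/\phi_H)})$ for directed graphs~\cite{LTW23}. The question is whether any loss over $O(\sqrt{\phi_H})$ is necessary.

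\subsection{Our Contributions and Techniques}

\head{Transport Plans as Lower Bounds on Cuts.}
Our main tool turns two points of a base polytope into a weighted graph whose cuts are controlled by the submodular function. We use it for two problems.

\sub{Application 1: Cheeger Rounding.} We show that no loss over $O(\sqrt{\phi_H})$ is necessary.

\sub{Application 2: Sparsest Cut.} We determine the exponent of the rank in the best multiplicative approximation, up to factors logarithmic in $r$ and $n$.

\head{Limits of Earlier Methods.}
One can replace every hyperedge by a graph, but the known replacements distort cuts by a factor of order $r$ for symmetric functions and $r^2$ in general~\cite{DDS+13}. One can instead write a metric relaxation, but this has only been done when the cut functions have extra monotone structure~\cite{COT23}. We do not approximate $F_e$ on all sets at once. We first round a candidate metric. If the rounding fails, then it exhibits two bases of each $F_e$, and we only need a graph that accounts for the difference between these two bases.

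Let $B(G)$ denote the base polytope of a submodular function $G$. For $a,b\in B(G)$, a \emph{transport plan} $y$ moves the positive part of $b-a$ onto its negative part, and $y(\delta S)$ is the mass that it moves between $S$ and its complement, in either direction. Section~\ref{sec:prelim} has the formal definitions. Put
$$\alpha(j):=110\Big\lceil\sqrt{j\lceil\log_2 2j\rceil}\,\Big\rceil .$$

\begin{theorem}[Transport between Bases (Section~\ref{sec:transport})]\label{th:transport}
Let $G$ be a rational submodular function on a set $X$ of $j$ elements with $G(\emptyset)=0$, and let $a,b\in B(G)$ be rational. A randomized algorithm computes a transport plan $y$ for $b-a$ such that, with probability at least $1-\zeta$,
$$y(\delta S)\le\alpha(j)\cdot\big(2G(S)-a(S)-b(S)\big)\qquad\text{for all }S\subseteq X.$$
Its running time is polynomial in $j$, $\log(1/\zeta)$, and the bit lengths of $a$, $b$ and the values of $G$.
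\end{theorem}

\head{Proof Intuition.}
We switch on the sources of $b-a$ one at a time in random order, and let the greedy algorithm decide which sinks absorb each of them. For a fixed $S$, the slack of the current base on $S$ falls when a source in $S$ is switched on, and rises when any other source is. The total variation of this slack is exactly $y(\delta S)$. A bounded function of $j$ bits that is monotone in each bit has total influence $O(\sqrt j)$. The main work is to choose the order of the sinks so that the slack is small on average for all $S$ simultaneously.

\head{(1) Application to Cheeger Rounding.}
All our algorithms succeed with probability at least $1-2^{-n}$.

\begin{theorem}[Rank-Free Cheeger Rounding (Section~\ref{sec:cheeger})]\label{th:cheeger}
There are an absolute constant $C$ and a randomized polynomial-time algorithm that, given a normalized submodular hypergraph $H$, finds a set $S$ with $\phi(S)\le C\sqrt{\phi_H}$.
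\end{theorem}

Hence the conjecture above is false unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The normalization can be relaxed considerably, and we can say how far. For a fixed rational $\kappa\in[0,1]$, call $H$ \emph{$\kappa$-bounded} if $F_e(S)\le\min\{|S|,|e\setminus S|\}^\kappa$ for all $e$ and all $\emptyset\ne S\subsetneq e$. The normalized case is $\kappa=0$.

\begin{theorem}[Threshold for Rank-Free Rounding (Sections~\ref{sec:cheeger} and~\ref{sec:lower})]\label{th:threshold}
In a $\kappa$-bounded submodular hypergraph, one can find in randomized polynomial time a set $S$ with
$$\phi(S)\le\begin{cases}O_\kappa(\sqrt{\phi_H})&\text{if }\kappa<1/2,\\ O\big(r^{(2\kappa-1)/4}\log^{3/4}r\cdot\sqrt{\phi_H}\big)&\text{if }\kappa\ge1/2.\end{cases}$$
For $\kappa>1/2$, every algorithm with polynomially many queries loses a factor $\Omega(r^{(2\kappa-1)/4}/\log^{1/4}r)$ over $\sqrt{\phi_H}$ on some instances.
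\end{theorem}

\head{Remarks.}
Our algorithm does not approximate the second eigenvalue, and we make no claim about that problem. In particular, Theorem~\ref{th:cheeger} is consistent with the SSEH-hardness results for hypergraphs in~\cite{CLTZ18}. There, the factor $\log r$ is shown to be necessary for the eigenvalue, whereas the lower bound for conductance has the form $\Omega(\sqrt{\phi_H\log r/r})$.

\head{Proof Intuition.}
A relaxation assigns a marginal $\rho_u$ to each vertex. We perturb the marginals by a small noise that never moves a vertex out of its scale, so that each hyperedge splits into independent pieces, one for each scale. A piece with $j$ vertices contributes $j$ units of volume. Rounding it costs only $O(\alpha(j)\,j^\kappa\log 2j)$ units, which is $O(j)$ when $\kappa<1/2$.

\head{(2) Application to Sparsest Cut.}
Given demands $D_{uv}\ge0$ on unordered pairs, the \emph{sparsity} of $S$ is $F(S)$ divided by the total demand that $S$ separates. For \emph{product demands} $D_{uv}=\mu_u\mu_v$, it equals $F(S)/\min\{\mu(S),\mu(V\setminus S)\}$ up to scaling and a factor of $2$.

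\begin{theorem}[Sparsest Cut (Section~\ref{sec:sparsest})]\label{th:sparsest}
In every submodular hypergraph, the minimum sparsity can be approximated in randomized polynomial time within $O(\sqrt{r\log r}\cdot\sqrt{\log n})$ for product demands, and within $O(\sqrt{r\log r}\cdot\log n)$ for general demands.
\end{theorem}

Svitkina and Fleischer~\cite{SF11} showed that a ratio $o(\sqrt{r/\log r})$ is impossible with polynomially many queries, already when $n=r$. So the exponent of $r$ is optimal, although a polylogarithmic gap remains.

\subsection{Related Work}

\sub{Multiplicative Approximations.}
The $O(\sqrt{\log n})$-approximation for graphs~\cite{ARV09} extends to directed graphs~\cite{ACMM05} and to hypergraphs~\cite{LMk16}. Chen, Orecchia and Tani~\cite{COT23} extend it to polymatroidal cut functions, using a flow decomposition for that class. Theorem~\ref{th:transport} plays the role of their decomposition for arbitrary submodular functions. For general cut functions and uniform demands, graph replacement~\cite{DDS+13} gives the ratio $O(r^2\sqrt{\log n})$, or $O(r\sqrt{\log n})$ in the symmetric case. Treating $F$ as a single function gives $O(\sqrt{n/\log n})$~\cite{SF11}.

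\sub{Techniques from Earlier Work.}
Rounding a mean vector plus or minus a small noise is how Yoshida~\cite{Yos19} deals with asymmetry, and our relaxation is the directed one of~\cite{ACMM05}. Our noise uses random Fourier features~\cite{RR07}, and we generate constraints by the round-or-cut method~\cite{CFLP00}. The balancing step in Section~\ref{sec:balance} is a fractional form of the multiple exchange property of bases~\cite{Gre73}. It realizes a fractional allocation by a distribution over permutations, as in~\cite{Cun85} and, for directed hypergraphs, in~\cite{CTWZ17}. Lemma~\ref{lem:variation} is a version of the influence bound for monotone functions~\cite{BT96}. The hard instances are those of~\cite{SF11}, rescaled.

\head{Paper Organization.}
Section~\ref{sec:prelim} collects the standard facts that we use. Section~\ref{sec:transport} constructs the transport plan, and Section~\ref{sec:cuts} converts plans into cutting planes. Sections~\ref{sec:cheeger} and~\ref{sec:sparsest} contain the two applications, and the latter ends with the lower bounds.

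\section{Bases, Plans and Metrics}\label{sec:prelim}

We assume that the weights and demands are integers at most $U$, and that the values of the $F_e$ are multiples of $1/U$ in $[0,U]$. Polynomial time means polynomial in $n$, $|E|$ and $\log U$. For a vector $\xi$, we write $\xi(S):=\sum_{u\in S}\xi_u$. A function or plan defined on a subset of $V$ is applied to $S\subseteq V$ by intersecting $S$ with that subset.

\head{Base Polytopes.}
For a submodular $G:2^X\to\R$ with $G(\emptyset)=0$, let
$$B(G):=\{\xi\in\R^X:\xi(S)\le G(S)\text{ for all }S,\ \xi(X)=G(X)\}.$$
The \emph{greedy vertex} of a permutation $(v_1,v_2,\dots)$ of $X$ has $\xi_{v_i}=G(\{v_1,\dots,v_i\})-G(\{v_1,\dots,v_{i-1}\})$.

\begin{fact}[\cite{Fuj05,GLS88,Sch00}]\label{fact:base}
\begin{enumerate}
\item Every greedy vertex lies in $B(G)$. In particular, $G(S)=\max_{\xi\in B(G)}\xi(S)$.
\item $G$ can be minimized in polynomial time, also with prescribed elements inside or outside the set. Given a rational $\xi\in B(G)$, one can compute in polynomial time a distribution over permutations whose greedy vertices have mean $\xi$.
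\item If the intersection of $B(G)$ with a box $\{l\le\xi\le l'\}$ is non-empty, then it is the base polytope of the submodular function $S\mapsto\min_{T\subseteq X}\{G(T)+l'(S\setminus T)-l(T\setminus S)\}$.
\end{enumerate}
\end{fact}

\begin{definition}[Transport Plan]
Let $q\in\R^X$ with $q(X)=0$. Its \emph{sources} are $P:=\{u:q_u>0\}$ and its \emph{sinks} are $N:=\{v:q_v<0\}$. A transport plan for $q$ is a non-negative matrix $y\in\R^{P\times N}$ with row sums $q_u$ and column sums $-q_v$. We write $y(\delta S)$ for the sum of $y_{uv}$ over the pairs with exactly one element in $S$.
\end{definition}

A plan has total mass $q(P)$, and for every $g\in\R^X$ it satisfies
\begin{equation}\label{eq:plan}
\langle q,g\rangle=\sum_{u,v}y_{uv}(g_u-g_v)\le\sum_{u,v}y_{uv}|g_u-g_v|.
\end{equation}

\head{Metrics of Negative Type.}
Add an auxiliary point $o$ to $V$. Let $\K$ be the cone of semimetrics $d$ on $V\cup\{o\}$ for which there are Euclidean vectors $Z_u$ with $d(u,v)=\|Z_u-Z_v\|^2$. The \emph{marginals} of $d$ are $\rho_u:=d(u,o)$. The triangle inequality gives
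\begin{equation}\label{eq:triangle}
|\rho_u-\rho_v|\le d(u,v)\le\rho_u+\rho_v.
\end{equation}
For $S\subseteq V$, the cut metric $d_S\in\K$ is $1$ on pairs with exactly one point in $S$, and $0$ on the others. Its marginals form the indicator vector of $S$. For demands $D$, a metric $d$ and a vector $x\in\R^V$, we write
$$D(d):=\sum_{\{u,v\}\subseteq V}D_{uv}\,d(u,v),\qquad D(x):=\sum_{\{u,v\}\subseteq V}D_{uv}|x_u-x_v|.$$

\begin{fact}[Line Embeddings \cite{Bou85,LLR95,ARV09,FHL08}]\label{fact:line}
Given a rational $d\in\K$ and demands $D$, one can compute in randomized polynomial time a vector $g\in\R^V$ with $|g_u-g_v|\le d(u,v)$ for all $u,v$, and $D(g)\ge D(d)/\beta$. Here $\beta=O(\log n)$ in general, and $\beta=O(\sqrt{\log n})$ for product demands.
\end{fact}

\head{Level Sets.}
The level sets of $x\in\R^V$ are the sets $\{u:x_u>t\}$, and the Lov\'asz extension of $F$ is $f(x):=\int_{\R}F(\{u:x_u>t\})\,dt$. Suppose that $x$ is non-increasing along a permutation of $V$, and let $\xi^e$ be the greedy vertex of $F_e$ for the induced permutation of $e$. Summation by parts gives $f(x)=\sum_ew_e\langle\xi^e,x\rangle$. Integrating over $t$ also gives the following rule:
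\begin{equation}\label{eq:sweep}
\text{if }F(S)\ge\lambda D(d_S)\text{ for every level set $S$ of $x$, then }f(x)\ge\lambda D(x).
\end{equation}

We use Hoeffding's inequality~\cite{Hoe63} in the following form, which holds for sampling with or without replacement. The mean of $L$ samples from an interval of length $1$ exceeds its expectation by more than $\epsilon$ with probability at most $e^{-2L\epsilon^2}$.

\section{Construction of the Transport Plan}\label{sec:transport}

In this section we prove Theorem~\ref{th:transport}. Put $q:=b-a$ and $R:=G-a$, so that both $0$ and $q$ lie in $B(R)$. We may assume $q\ne0$. Let $P$ and $N$ be the sources and sinks of $q$, and let $k:=|P|\le j-1$. The function
$$h(S):=R(S)-\tfrac12q(S)=\tfrac12\big(2G(S)-a(S)-b(S)\big)$$
is submodular and non-negative. Our goal is a plan with $y(\delta S)\le2\alpha(j)h(S)$ for all $S$.

\head{Proof Strategy.}
For each set $A$ of active sources and each permutation $\pi$ of the sinks, we define a base $\xi^{A,\pi}$ that is monotone in $A$. We then find a distribution of $\pi$ under which these bases average to $q/2$ on a sample of sets $A$. The slack on $S$ then has mean $h(S)$ on the sample. The slack may have a heavy tail, so only a truncated version of this statement extends beyond the sample. The truncated statement bounds the crossing mass of a random plan outside a rare event, and a rejection step makes the rare event harmless.

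\subsection{A Monotone Family of Bases}

Intersect $B(R)$ with the box of vectors $\xi$ in which each $\xi_u$ lies between $0$ and $q_u$. By Fact~\ref{fact:base}, the result is $B(R^\circ)$ for a submodular function $R^\circ$ that we can evaluate in polynomial time. This polytope contains $0$ and $q$. Its points sum to zero, are non-negative on $P$, are non-positive on $N$, and vanish elsewhere. Since $R^\circ(S)$ is the maximum of $\xi(S)$ over the polytope,
\begin{equation}\label{eq:tight}
R^\circ(A)=q(A)\quad\text{and}\quad R^\circ(A\cup N)=0\qquad\text{for all }A\subseteq P.
\end{equation}

For $A\subseteq P$ and a permutation $\pi$ of $N$, let $\xi^{A,\pi}$ be the greedy vertex of $R^\circ$ for a permutation that lists $A$ first, then $N$ according to $\pi$, and then the remaining elements.

\begin{lemma}[Monotonicity]\label{lem:monotone}
The vector $\xi^{A,\pi}\in B(R)$ equals $q$ on $A$, and vanishes outside $A\cup N$. For each $v\in N$, the coordinate $\xi^{A,\pi}_v$ is non-increasing in $A$. Moreover, $\xi^{\emptyset,\pi}=0$ and $\xi^{P,\pi}=q$.
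\end{lemma}

\begin{proof}
By~\eqref{eq:tight}, the vector sums to $q(A)$ on $A$, and to $0$ on $A\cup N$. The box constraints then determine all coordinates outside $N$. They also determine the coordinates in $N$ when $A=\emptyset$ or $A=P$. If $T$ is the set of sinks before $v$ in $\pi$, then $\xi^{A,\pi}_v=R^\circ(A\cup T\cup\{v\})-R^\circ(A\cup T)$. This is non-increasing in $A$ by submodularity.
\end{proof}

\subsection{Balancing the Order of the Sinks}\label{sec:balance}

\begin{lemma}[Balancing]\label{lem:balance}
Let $\mathcal A$ be a list of subsets of $P$ made up of complementary pairs $(A,P\setminus A)$. In time polynomial in the input and $|\mathcal A|$, one can compute a distribution $\nu$ over permutations of $N$ with $\E_{\pi\sim\nu}\E_{A\in\mathcal A}\,\xi^{A,\pi}=q/2$.
\end{lemma}

\begin{proof}
Outside $N$, the identity holds for every $\nu$, because each source lies in half of the sets. For $T\subseteq N$, define $\Gamma(T):=\E_{A\in\mathcal A}[R^\circ(A\cup T)-R^\circ(A)]$. This function is submodular, and its greedy vertex for $\pi$ is the restriction of $\E_{A\in\mathcal A}\,\xi^{A,\pi}$ to $N$. By Fact~\ref{fact:base}, it is enough to show that the restriction of $q/2$ to $N$ lies in $B(\Gamma)$.

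By~\eqref{eq:tight}, $\Gamma(N)=-q(P)/2=q(N)/2$. Since $q$ and $0$ lie in $B(R^\circ)$, we also have
$$R^\circ(A\cup T)+R^\circ((P\setminus A)\cup T)\ge R^\circ(P\cup T)+R^\circ(T)\ge q(P)+q(T).$$
Subtracting $R^\circ(A)+R^\circ(P\setminus A)=q(P)$ and averaging over the pairs gives $\Gamma(T)\ge q(T)/2$.
\end{proof}

\head{The Sampling Distribution.}
For $0\le i\le k$, let $\theta_i:=1/\big\lfloor\sqrt{\max\{1,\min\{i,k-i\}\}}\big\rfloor$, and let $\Theta:=\sum_i\theta_i$. Since $\lfloor\sqrt z\rfloor\ge\sqrt z/2$ for $z\ge1$,
\begin{equation}\label{eq:theta}
\theta_i\ge1/\sqrt k\qquad\text{and}\qquad\Theta\le2+4\sqrt{2k}\le8\sqrt k.
\end{equation}
Let $\sigma$ be the distribution that picks $i$ with probability $\theta_i/\Theta$, and then a uniformly random $i$-subset of $P$. It is invariant under complementation.

\head{Truncated Slack.}
Put $K:=32j^6$. For $S\subseteq X$, define the slack $\Delta_S(A,\pi):=R(S)-\xi^{A,\pi}(S)\ge0$, and its truncation
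$$\psi_S(A,\pi):=\begin{cases}\min\{1,\Delta_S(A,\pi)/(Kh(S))\}&\text{if }h(S)>0,\\ \mathbf 1[\Delta_S(A,\pi)>0]&\text{if }h(S)=0.\end{cases}$$
Draw $L:=\lceil K^2\ln(2^{j+2}j!/\zeta)\rceil$ independent sets from $\sigma$. Let $\mathcal A$ consist of these sets and their complements, and compute $\nu$ by Lemma~\ref{lem:balance}.

\begin{lemma}[Truncated Slack Is Small]\label{lem:truncated}
With probability at least $1-\zeta/4$,
\begin{equation}\label{eq:small}
\E_{\pi\sim\nu}\E_{A\sim\sigma}\,\psi_S(A,\pi)\le2/K\qquad\text{for all }S\subseteq X.
\end{equation}
\end{lemma}

\begin{proof}
For $\pi\sim\nu$ and $A$ uniform in $\mathcal A$, the mean of $\Delta_S$ is exactly $h(S)$. Hence the mean of $\psi_S$ is at most $1/K$, also when $h(S)=0$.

For fixed $S$ and $\pi$, the averages of $\psi_S(\cdot,\pi)$ over the $L$ pairs are independent, lie in $[0,1]$, and have mean $\E_{A\sim\sigma}\psi_S(A,\pi)$. Apply Hoeffding's inequality and a union bound over the at most $2^jj!$ choices of $(S,\pi)$. With probability at least $1-\zeta/4$, none of these means exceeds its empirical value by more than $1/K$. This holds for all $\pi$ simultaneously, so we may average it over $\nu$.
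\end{proof}

From now on, we fix $\nu$ and assume~\eqref{eq:small}.

\subsection{Plans from Random Chains}

A \emph{trial} draws $\pi\sim\nu$ and, independently, a uniformly random order $u_1,\dots,u_k$ of $P$. With $A_i:=\{u_1,\dots,u_i\}$, it outputs
$$y_{u_iv}:=\xi_v^{A_{i-1},\pi}-\xi_v^{A_i,\pi}\qquad(1\le i\le k,\ v\in N).$$
By Lemma~\ref{lem:monotone}, $y$ is non-negative. Its column sums telescope to $-q_v$. Its row sums are $q_{u_i}$, because $\xi^{A,\pi}(N)=-q(A)$. So $y$ is a transport plan for $q$.

Fix $S$, and abbreviate $\Delta_i:=\Delta_S(A_i,\pi)$ and $\psi_i:=\psi_S(A_i,\pi)$. Let $\varepsilon_u:=-1$ for $u\in S$, and $\varepsilon_u:=1$ otherwise. If $u_i\in S$, then $\Delta_i-\Delta_{i-1}=-\sum_{v\notin S}y_{u_iv}$. If $u_i\notin S$, then $\Delta_i-\Delta_{i-1}=\sum_{v\in S}y_{u_iv}$. In both cases, $\varepsilon_{u_i}(\Delta_i-\Delta_{i-1})$ is the mass that $u_i$ sends to the other side of the cut. Therefore
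\begin{equation}\label{eq:variation}
y(\delta S)=\sum_{i=1}^k\varepsilon_{u_i}(\Delta_i-\Delta_{i-1}),
\end{equation}
and every term is non-negative. The truncated sum $T_S:=\sum_{i=1}^k\varepsilon_{u_i}(\psi_i-\psi_{i-1})$ also has non-negative terms, since $\psi_i$ is a non-decreasing function of $\Delta_i$.

Each $A_i$ is a uniformly random $i$-subset of $P$, so~\eqref{eq:theta} and~\eqref{eq:small} give
\begin{equation}\label{eq:means}
\sum_{i=0}^k\theta_i\,\E\psi_i\le\frac{16\sqrt j}{K},\qquad\sum_{i=0}^k\E\psi_i\le\frac{16j}{K}.
\end{equation}

\begin{lemma}[Variation of the Truncated Slack]\label{lem:variation}
With $t:=\sqrt{2\ln(jK)}$, we have $\E T_S\le(32t\sqrt j+8)/K$.
\end{lemma}

\begin{proof}
Let $\bar\varepsilon(A)$ be the mean of $\varepsilon$ over $A$, with $\bar\varepsilon(\emptyset):=0$. Given $\pi$ and the set $A_i$, the element $u_i$ is uniform in $A_i$ if $i>0$, and $u_{i+1}$ is uniform in $P\setminus A_i$ if $i<k$. Collecting the coefficient of each $\psi_i$, we get
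$$\E T_S=\sum_{i=0}^k\E[\psi_iY_i],\qquad Y_i:=\bar\varepsilon(A_i)-\bar\varepsilon(P\setminus A_i).$$
For $0<i<k$, Hoeffding's inequality shows that each of $\bar\varepsilon(A_i)$ and $\bar\varepsilon(P\setminus A_i)$ is within $t\theta_i$ of $\bar\varepsilon(P)$, except with probability $2e^{-t^2/2}$. Hence $|Y_i|\le2t\theta_i$, except with probability $4e^{-t^2/2}$. For $i\in\{0,k\}$, this bound always holds. Using $0\le\psi_i\le1$, $|Y_i|\le2$ and~\eqref{eq:means}, we conclude that
$$\E T_S\le2t\sum_i\theta_i\,\E\psi_i+8(k+1)e^{-t^2/2}\le\frac{32t\sqrt j+8}{K}.\qedhere$$
\end{proof}

\head{Rejecting Bad Trials.}
For $u\in P$ and $v\in N$, let $h_{uv}$ be the minimum of $h(S)$ over the sets that contain exactly one of $u$ and $v$. It takes two submodular minimizations to compute. Put $M:=8j^3$, and call a trial \emph{tame} if $y_{uv}\le Mh_{uv}$ for all $u,v$. There are at most $j^2/4$ pairs, so a tame trial satisfies
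\begin{equation}\label{eq:crude}
y(\delta S)\le2j^5h(S)\qquad\text{for all }S.
\end{equation}

\begin{lemma}[Tame Trials]\label{lem:tame}
A trial is tame with probability at least $1/2$. Moreover, for every $S$,
$$\E[y(\delta S)\mid\text{tame}]\le(64t\sqrt j+18)\,h(S).$$
\end{lemma}

\begin{proof}
Fix $u,v$, and let $S$ attain $h_{uv}$. By~\eqref{eq:means} and Markov's inequality, all $\psi_i$ are less than $M/K<1$, except with probability $16j/M$. In that case, all $\Delta_i$ lie in $[0,Mh_{uv}]$. The entry $y_{uv}$ is at most one term of~\eqref{eq:variation}, so $y_{uv}\le Mh_{uv}$. A union bound over the pairs gives failure probability at most $4j^3/M=1/2$.

Now let $S$ be arbitrary. If all $\psi_i<1$, then no truncation occurs, and $y(\delta S)=Kh(S)T_S$; when $h(S)=0$, both sides vanish. By~\eqref{eq:means}, the complementary event has probability at most $16j/K$, and on it we use~\eqref{eq:crude}. Since $T_S\ge0$,
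$$\E[y(\delta S)\mathbf 1_{\text{tame}}]\le Kh(S)\,\E T_S+2j^5h(S)\cdot\frac{16j}{K}\le(32t\sqrt j+9)\,h(S).$$
Dividing by the probability of being tame completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:transport}]
Let $L':=\lceil2j^{10}\ln(2^{j+2}/\zeta)\rceil$, and run $8L'$ trials. By Hoeffding's inequality, at least $L'$ of them are tame, except with probability $\zeta/4$. Output the average of the first $L'$ tame plans, or any plan if there are too few. An average of plans is again a plan.

By~\eqref{eq:crude}, Lemma~\ref{lem:tame}, Hoeffding's inequality and a union bound over $S$, the average satisfies $y(\delta S)\le(64t\sqrt j+19)h(S)$ for all $S$, except with probability $\zeta/4$. Since $t^2=2\ln(32j^7)\le14\ln 2j$, this is at most $2\alpha(j)h(S)$. Lemma~\ref{lem:truncated} accounts for another $\zeta/4$ of the failure probability. The last $\zeta/4$ covers the simulation of rational probabilities by fair coins.
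\end{proof}

\section{From Transport Plans to Cutting Planes}\label{sec:cuts}

Both applications round a metric $d\in\K$ to two vectors $x^\pm=\rho\pm\eta g$. This section shows how to bound the cost of these vectors by a linear form that also gives a lower bound on every cut.

We say that an ordered partition of $V$ into \emph{windows} is \emph{compatible} with $x$ if $x_u\ge x_v$ whenever $u$ is in an earlier window than $v$. Sums over pairs $(e,W)$ range over hyperedges and windows that intersect. We write $\alpha_{e,W}:=\alpha(|e\cap W|)$.

\begin{lemma}[Certificate]\label{lem:certificate}
Let $d\in\K$ have marginals $\rho$, and let $x^\pm:=\rho\pm\eta g$ for some $g\in\R^V$ and $\eta>0$, all rational. Suppose that we are given windows compatible with both $x^+$ and $x^-$. In randomized polynomial time, with exponentially small failure probability, one can compute plans $y^{e,W}$ on the sets $e\cap W$ and a linear form $\Psi$ on metrics with the following properties.
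\begin{enumerate}
\item $\Psi(d_S)\le2F(S)$ for all $S\subseteq V$.
\item $\displaystyle f(x^+)+f(x^-)\le\Psi(d)+\sum_{e,W}w_e\sum_{u,v}y^{e,W}_{uv}\Big(\eta|g_u-g_v|-\frac{d(u,v)}{\alpha_{e,W}}\Big)$.
\item If $H$ is $\kappa$-bounded, then $y^{e,W}$ has total mass at most $2|e\cap W|^\kappa$.
\end{enumerate}
The coefficients of $\Psi$ are bounded by a polynomial in $n$, $|E|$ and $U$.
\end{lemma}

\begin{proof}
List $V$ window by window, and within each window by non-increasing $x^+$. Let $b^e$ be the corresponding greedy vertex of $F_e$. Define $a^e$ in the same way from $x^-$. By compatibility,
\begin{equation}\label{eq:greedy}
f(x^+)+f(x^-)=\sum_ew_e\big(\langle a^e+b^e,\rho\rangle+\eta\langle b^e-a^e,g\rangle\big).
\end{equation}

Let $I$ be the set of vertices of $e$ in windows earlier than $W$. On $e\cap W$, define $G_{e,W}(T):=F_e(I\cup T)-F_e(I)$. The restrictions of $a^e$ and $b^e$ to $e\cap W$ are greedy vertices of $G_{e,W}$. Let $y^{e,W}$ be the plan that Theorem~\ref{th:transport} gives for them. For a metric $d'$ with marginals $\rho'$, set
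$$\Psi(d'):=\sum_ew_e\langle a^e+b^e,\rho'\rangle+\sum_{e,W}\frac{w_e}{\alpha_{e,W}}\sum_{u,v}y^{e,W}_{uv}\,d'(u,v).$$

By Theorem~\ref{th:transport}, $\Psi(d_S)\le2\sum_{e,W}w_eG_{e,W}(S)$. By submodularity,
$$G_{e,W}(S)\le F_e(S\cap(I\cup W))-F_e(S\cap I),$$
and the right side telescopes over the windows to $F_e(S)$. This proves the first property. The second follows from~\eqref{eq:greedy} and~\eqref{eq:plan}.

Finally, let $P\subseteq e\cap W$ be the set of sources of $y^{e,W}$. Since $a^e(e)=0$, the mass of the plan is
$$b^e(P)-a^e(P)=b^e(P)+a^e(e\setminus P)\le F_e(P)+F_e(e\setminus P).$$
This is at most $2U$ in general, which bounds the coefficients of $\Psi$. It is at most $2|P|^\kappa$ if $H$ is $\kappa$-bounded.
\end{proof}

\begin{lemma}[Round or Cut]\label{lem:ellipsoid}
Let $p\ge1$ be an integer. Suppose that an oracle, given a rational $d\in\K$, returns a rational linear form $\ell$ with $\ell(d)\ge0$, whose coefficients have absolute values summing to at most $2^p$. There is an algorithm that makes $\mathrm{poly}(n,p)$ calls of bit length $\mathrm{poly}(n,p)$, after which the following holds. For every $S\subseteq V$, some returned form has $\ell(d_S)>-2^{-p}$.
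\end{lemma}

\begin{proof}
Run the central-cut ellipsoid method~\cite[Section~3.2]{GLS88}, starting from a ball that contains all vectors with entries in $[0,2]$. If the center is not in $\K$, cut with a violated triangle inequality or semidefiniteness constraint. Otherwise, call the oracle and keep the side on which $\ell$ is at most its value at the center. If the oracle returns the zero form, stop.

Suppose that every returned form has $\ell(d_S)\le-2^{-p}$. Let $d_1$ be the uniform metric. Every vector within $1/(n+1)$ of $d_1$ in each entry lies in $\K$. Indeed, it satisfies the triangle inequalities, and for $c$ with $\sum_u c_u=0$ the perturbation changes $-\sum_{u,v}c_uc_vd_1(u,v)=\|c\|_2^2$ by at most $\|c\|_1^2/(n+1)\le\|c\|_2^2$.

With $\epsilon:=2^{-2p-2}$, it follows that the cube with center $d_S+\epsilon d_1$ and side $2\epsilon/(n+1)$ lies in $\K$. On this cube, every returned form is at most $-2^{-p}+2^p\cdot2\epsilon<0$. So the cube is never cut. This is impossible, because after $\mathrm{poly}(n,p)$ steps the ellipsoid has smaller volume than the cube.
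\end{proof}

We call our randomized subroutines only polynomially many times. We may therefore make all of them succeed with total probability at least $1-2^{-n}$, and we assume below that they do.

\section{Rank-Free Cheeger Rounding}\label{sec:cheeger}

Let $H$ be $\kappa$-bounded, and let $\Lambda$ be a positive integer within a factor of $2$ of $\max_{1\le j\le r}j^{\kappa-1/2}(\log_22j)^{3/2}$. Then $\Lambda=O_\kappa(1)$ for $\kappa<1/2$, and $\Lambda=O(r^{\kappa-1/2}\log^{3/2}r)$ for $\kappa\ge1/2$. Hence the following lemma implies Theorem~\ref{th:cheeger} and the upper bounds in Theorem~\ref{th:threshold}.

\begin{lemma}[Rounding Guarantee]\label{lem:main}
A set $S$ with $\phi(S)\le C\sqrt{\Lambda\phi_H}$ can be found in randomized polynomial time, where $C$ is an absolute constant.
\end{lemma}

\head{Volume and Spread.}
For $d\in\K$, let $\vol(d):=\sum_u\omega_u\rho_u$. Write $\spr(d)$ and $\spr(x)$ for $D(d)$ and $D(x)$ with the demands $D_{uv}=\omega_u\omega_v/\omega(V)$. Then $\vol(d_S)=\omega(S)$, and
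\begin{equation}\label{eq:spread}
\tfrac12\min\{\omega(S),\omega(V\setminus S)\}\le\spr(d_S)\le\min\{\omega(S),\omega(V\setminus S)\}.
\end{equation}

\subsection{Noise That Stays within a Scale}

For a vector $g$ and a set $X\subseteq V$, define the \emph{stretch}
$$\Xi(X):=\max_{u,v\in X}\frac{(g_u-g_v)^2}{d(u,v)},$$
where $0/0:=0$ and a positive number divided by $0$ is $\infty$.

\begin{lemma}[Noise]\label{lem:noise}
There are absolute constants $c_1,C_1>0$ with the following property. Given a rational $d\in\K$ with $\spr(d)\ge\vol(d)/4$, one can compute in randomized polynomial time windows and a vector $g$ such that:
\begin{enumerate}
\item the windows are compatible with $\rho+\eta g$ whenever $|\eta|\le1$;
\item $\spr(g)\ge c_1\vol(d)$;
\item $\sum_{e,W}w_e\,\alpha_{e,W}\lceil|e\cap W|^\kappa\rceil\,\Xi(e\cap W)\le C_1\Lambda\vol(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\vol(d)=0$, take $g=0$ and one window. Otherwise, pick $\tau\in\{0,1\}$ uniformly at random. For each $s=2^\tau4^i$ with $i\in\mathbb Z$, the vertices with $\rho_u\in[s,4s)$ form the window of \emph{scale} $s$. Order the non-empty windows by decreasing scale. The vertices with $\rho_u=0$ form a last window, on which we put $g=0$.

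For each window of scale $s$, draw a standard Gaussian vector $\gamma$ and a uniform angle $\vartheta\in[0,2\pi)$, all independently. With vectors $Z_u$ that represent $d$, define for $u$ in this window
$$m_u:=\min\{\rho_u-s,\;4s-\rho_u\},\qquad g_u:=m_u\cos\big(\langle\gamma,Z_u\rangle/\sqrt s+\vartheta\big).$$
Then $\rho_u+\eta g_u\in[s,4s]$ for $|\eta|\le1$, which gives the first property.

\sub{Lower bound on the spread.}
Consider a pair with $\rho_u\ge\rho_v$ and $\rho_u>0$, and condition on $\tau$. If $u$ and $v$ are in different windows, then $g_v$ has mean zero and is independent of $g_u$. Hence
$$\E|g_u-g_v|\ge\E|g_u|=\frac2\pi m_u\ge\frac{m_u\,d(u,v)}{\pi\rho_u},$$
where we used~\eqref{eq:triangle}. Suppose instead that they share a window of scale $s$. Their phases differ by a centered Gaussian $\varphi$ with variance $z=d(u,v)/s\le8$. Averaging over $\vartheta$ gives $\frac2\pi|m_ue^{\mathrm i\varphi}-m_v|\ge\frac2\pi m_u|\sin\varphi|$. Moreover, $\E|\sin\varphi|\ge\E\sin^2\varphi=(1-e^{-2z})/2\ge z/17$ by concavity on $[0,8]$. Since $s\le\rho_u$, in both cases
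$$\E\big[|g_u-g_v|\;\big|\;\tau\big]\ge\frac{2}{17\pi}\cdot\frac{m_u}{\rho_u}\,d(u,v).$$

Let $s_0$ be the power of two with $s_0\le\rho_u<2s_0$. The two values of $m_u$ are $\rho_u-s_0$ and $\min\{\rho_u-s_0/2,\,2s_0-\rho_u\}$. Their sum is at least $s_0/2\ge\rho_u/4$, so $\E m_u\ge\rho_u/8$. Thus $\E|g_u-g_v|\ge d(u,v)/214$ for every pair, and
$$\E\,\spr(g)\ge\spr(d)/214\ge\vol(d)/856.$$
On the other hand, $|g_u|\le\rho_u$ implies that $\spr(g)\le\vol(d)$ always holds. So $\spr(g)\ge\vol(d)/2000$ with probability at least $1/2000$.

\sub{Upper bound on the stretch.}
Let $u$ and $v$ share a window of scale $s$. If $d(u,v)=0$, then $g_u=g_v$. Otherwise, $\chi_{uv}:=\langle\gamma,Z_u-Z_v\rangle/\sqrt{d(u,v)}$ is a standard Gaussian. We have $m_v\le3s/2$, and~\eqref{eq:triangle} gives $|m_u-m_v|\le d(u,v)\le8s$. Therefore
$$|g_u-g_v|\le d(u,v)+\tfrac32\sqrt{s\,d(u,v)}\,|\chi_{uv}|\le\sqrt{s\,d(u,v)}\,\big(\sqrt8+\tfrac32|\chi_{uv}|\big).$$
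Let $j:=|e\cap W|$. The largest square among at most $j^2$ standard Gaussians has expectation $O(\log2j)$. So, given $\tau$, we have $\E\,\Xi(e\cap W)=O(s\log2j)$, and
$$\alpha(j)\lceil j^\kappa\rceil\,\E\,\Xi(e\cap W)=O\big(s\,j^{\kappa+1/2}\log^{3/2}2j\big)=O(\Lambda js)=O\Big(\Lambda\sum_{u\in e\cap W}\rho_u\Big).$$
The last window has stretch zero. Multiplying by $w_e$ and summing, the left side of the third property has expectation $O(\Lambda\vol(d))$. By Markov's inequality, for a large constant $C_1$ the third property fails with probability at most $1/4000$.

All three properties thus hold together with constant probability. The last two can be checked, so we repeat until they hold. It suffices to compute the cosines to polynomially many bits, keeping them in $[-1,1]$ and equal on points at distance zero. The error in $g$ is then negligible compared with the smallest positive distance, and affects only the constants.
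\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}

\head{Initial Reductions.}
We can test whether $\phi_H=0$, and find a set of cost zero if so, by minimizing $F$ over the sets that contain $u$ and avoid $v$, for every pair $u,v$. Hence assume $\phi_H\ge1/(U\omega(V))$. The vertex of smallest degree shows that $\phi_H\le1$.

We run the algorithm both on $H$ and on the instance with cut functions $T\mapsto F_e(e\setminus T)$, complementing the outputs of the latter. So we may assume that some optimal set $S^*$ has $\omega(S^*)\le\omega(V)/2$. We also try all of the polynomially many relevant powers of two $\eta\le1$, and return the best set found in any run. It remains to analyze the run with
$$\eta^2\Lambda\le\phi_H<4\eta^2\Lambda.$$

\head{The Oracle.}
Let $C:=(9+C_1/2)/(2c_1)$. We apply Lemma~\ref{lem:ellipsoid}, and answer a query $d\in\K$ as follows.
\begin{enumerate}
\item If $\spr(d)<\vol(d)/4$, return the form $\ell:=\vol/4-\spr$.
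\item Otherwise, compute windows and $g$ by Lemma~\ref{lem:noise}, and let $x^\pm:=\rho\pm\eta g$. If a non-trivial level set of $x^+$ or $x^-$ has conductance at most $C\eta\Lambda$, output it and end the run.
\item Otherwise, compute $\Psi$ by Lemma~\ref{lem:certificate}, and return the form $\ell:=\Psi-9\eta^2\Lambda\vol$.
\end{enumerate}
A set output in Step~2 has conductance at most $C\eta\Lambda\le C\sqrt{\Lambda\phi_H}$, as desired. We show that such a set is always output.

\head{The Forms Are Non-Negative at the Query.}
This is clear in Step~1. In Step~3, every level set $S$ of $x^\pm$ satisfies $F(S)\ge C\eta\Lambda\spr(d_S)$, by~\eqref{eq:spread}. Since $x^+-x^-=2\eta g$, rule~\eqref{eq:sweep} gives
\begin{equation}\label{eq:below}
f(x^+)+f(x^-)\ge C\eta\Lambda\big(\spr(x^+)+\spr(x^-)\big)\ge2C\eta^2\Lambda\spr(g)\ge(9+C_1/2)\,\eta^2\Lambda\vol(d).
\end{equation}
For $u,v\in e\cap W$, the inequality between the arithmetic and geometric means gives
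$$\eta|g_u-g_v|-\frac{d(u,v)}{\alpha_{e,W}}\le\frac{\eta^2}{4}\,\alpha_{e,W}\,\Xi(e\cap W).$$
We insert this into the second property of Lemma~\ref{lem:certificate}, and use the mass bound $2|e\cap W|^\kappa$. The third property of Lemma~\ref{lem:noise} then yields
\begin{equation}\label{eq:above}
f(x^+)+f(x^-)\le\Psi(d)+\tfrac12C_1\eta^2\Lambda\vol(d).
\end{equation}
Together, \eqref{eq:below} and~\eqref{eq:above} say that $\ell(d)\ge0$.

\head{The Forms Are Negative at the Optimum.}
In Step~1, \eqref{eq:spread} gives $\ell(d_{S^*})\le-\omega(S^*)/4\le-1/4$. In Step~3, the first property of Lemma~\ref{lem:certificate} gives
$$\ell(d_{S^*})\le(2\phi_H-9\eta^2\Lambda)\,\omega(S^*)\le-\eta^2.$$
The coefficients of all these forms are bounded independently of the query. Hence we can fix in advance a polynomially bounded $p$ such that they meet the coefficient bound of Lemma~\ref{lem:ellipsoid} and satisfy $\ell(d_{S^*})\le-2^{-p}$. By that lemma, the oracle cannot answer every query with a form. So the run ends in Step~2, which proves Lemma~\ref{lem:main}.\qed

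\section{Sparsest Cut and Query Lower Bounds}\label{sec:sparsest}

For a multiplicative guarantee, one window suffices, and no bound on the growth of the cut functions is needed.

\begin{proof}[Proof of Theorem~\ref{th:sparsest}]
Let $S^*$ have minimum sparsity $\OPT$. The case $\OPT=0$ is solved by submodular minimization, applied to each pair with positive demand. Otherwise, we try powers of two, and consider the run with $\OPT\le\lambda<2\OPT$. Put $\alpha:=\alpha(r)$, and let $\beta$ be as in Fact~\ref{fact:line}, rounded up to an integer.

We apply Lemma~\ref{lem:ellipsoid}. Given $d\in\K$, compute $g$ by Fact~\ref{fact:line}, and let $x^\pm:=\rho\pm g/\alpha$. If a level set of $x^+$ or $x^-$ has sparsity at most $2\alpha\beta\lambda$, output it. Otherwise, rule~\eqref{eq:sweep} gives
$$f(x^+)+f(x^-)\ge2\alpha\beta\lambda\cdot\frac2\alpha D(g)\ge4\lambda D(d).$$
In this case, apply Lemma~\ref{lem:certificate} with the single window $V$ and $\eta=1/\alpha$. Since $|g_u-g_v|\le d(u,v)$ and $\alpha_{e,V}\le\alpha$, its second property gives $f(x^+)+f(x^-)\le\Psi(d)$. We return $\ell:=\Psi-4\lambda D$, which is non-negative at $d$.

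Every returned form satisfies $\ell(d_{S^*})\le(2\OPT-4\lambda)D(d_{S^*})\le-2\lambda$. So Lemma~\ref{lem:ellipsoid}, with a polynomially bounded $p$, shows that a set is output. Its sparsity is at most $4\alpha\beta\cdot\OPT$.
\end{proof}

\subsection{Lower Bounds}\label{sec:lower}

The next lemma completes the proof of Theorem~\ref{th:threshold}. Its second bound is that of Svitkina and Fleischer~\cite{SF11}, and both bounds use their construction.

\begin{lemma}[Query Lower Bounds]
Fix $\kappa\in[0,1]$, and consider a randomized algorithm that makes polynomially many value queries. For every even $r$, there is a $\kappa$-bounded instance with $n=r$ on which, with probability at least $9/10$, its output $S$ satisfies
$$\phi(S)=\Omega\Big(\frac{r^{(2\kappa-1)/4}}{\log^{1/4}r}\Big)\sqrt{\phi_H}\qquad\text{and}\qquad\phi(S)=\Omega\Big(\sqrt{\frac{r}{\log r}}\Big)\phi_H.$$
\end{lemma}

\begin{proof}
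There is one hyperedge $V$, of weight $1$, so all degrees are $1$. Let $m:=r/2$, let $Q$ bound the number of queries, and let $t:=\lceil\sqrt{2r\ln(10Q+10)}\rceil$. For a uniformly random set $T$ of $m$ vertices, define
$$G_0(S):=\min\{|S|,r-|S|\},\qquad G_T(S):=\min\{G_0(S),\;t+|S\triangle T|\}.$$
We have
$$\tfrac12\big(G_T(S)+|S|\big)=\min\Big\{m,\ |S\setminus T|+\min\{|S\cap T|,(m+t)/2\}\Big\}.$$
The right side is a truncation of a monotone submodular function, so $G_T$ is submodular. Let $c$ be the power of two in $(m^{\kappa-1}/2,\,m^{\kappa-1}]$. Since $ci\le i^\kappa$ for $1\le i\le m$, the cut functions $cG_0$ and $cG_T$ are both $\kappa$-bounded.

If $G_T(S)\ne G_0(S)$, then $t+|S\triangle T|<m$, which means $|S\cap T|>|S|/2+t/2$. For fixed $S$, this has probability at most $e^{-t^2/(2r)}$ by Hoeffding's inequality. Run the algorithm on $cG_0$, and count its output as one more query. With probability at least $9/10$, the two functions agree on all queried sets. In that case, the algorithm behaves identically on $cG_T$, and its output there has conductance $c$. By averaging, the same holds for some fixed $T$.

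On this instance, $\phi_H\le\phi(T)\le ct/m$. Hence $c/\phi_H\ge m/t$ and $c/\sqrt{\phi_H}\ge\sqrt{m^\kappa/(2t)}$. The lemma follows, since $t=O(\sqrt{r\log r})$.
\end{proof}

\end{document}
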